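# Maximum likelihood is efficient in the bounded-degree block model down to the Kesten–Stigum threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymptotic normality of maximum likelihood in the stochastic block model is known when the average degree grows faster than log n. We prove it at constant average degree, for the symmetric two-community model with positive edge probabilities, everywhere above the Kesten–Stigum threshold. Below the threshold no consistent estimator exists. We also prove local asymptotic normality and compute the Fisher information, which is strictly smaller than when the labels are observed.

## 1. The problem and the result

Let $\theta=(d,\lambda)$ with $d>0$ and $|\lambda|<1$. Draw independent uniform signs $\sigma_1,\dots,\sigma_n$ and put $\tau_{ij}=\sigma_i\sigma_j$. Given $\sigma$, join each pair independently with probability $\frac dn(1+\lambda\tau_{ij})$. Only the graph $G$ is observed. Write $p_\theta(G)$ for the likelihood and $p^c_\theta(\sigma,G)$ for the complete likelihood.

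### Previous results

*Growing degree.* Following Celisse, Daudin and Pierre [3], Bickel, Choi, Chang and Zhang [1] proved asymptotic normality of the maximum likelihood estimator (MLE) when $d/\log n\to\infty$. Brault, Keribin and Mariadassou [2] treated latent block models and corrected the argument for parameters with label symmetries. Mariadassou and Tabouy [10] treated sampled graphs. In all these regimes the labels can be recovered exactly, and hiding them costs no information asymptotically.

*Bounded degree.* Here a positive fraction of the labels cannot be recovered. Decelle, Krzakala, Moore and Zdeborová [5] proposed learning $\theta$ by maximizing the likelihood, and predicted a threshold at $d\lambda^2=1$. Mossel, Neeman and Sly [13] proved that no consistent estimator exists when $d\lambda^2<1$. For $d\lambda^2>1$ they gave a consistent estimator based on short cycles. Ghandali [7] recently studied the Fisher information carried by short cycle counts.

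To my knowledge, neither the limit law of the MLE nor the optimal asymptotic variance for $\lambda$ was known at any bounded degree. We determine both.

### Statement

Let $\mu$ be a law on $[-1,1]$ that is symmetric under $x\mapsto-x$. Take $k\sim\mathrm{Poisson}(t)$ and i.i.d. $x_1,\dots,x_k\sim\mu$. Define

$$Z_\pm=\prod_{j\le k}(1\pm\lambda x_j),\quad Z=\frac{Z_++Z_-}2,\quad X=\frac{Z_+-Z_-}{Z_++Z_-},\quad (Q_t\mu)(f)=E[Zf(X)].$$

This is the belief propagation recursion. On the Poisson broadcast tree, $Q_t^r\mu$ is the law of the posterior mean of the root spin, given independent observations at depth $r$ whose posterior means have law $\mu$.

We use the standard convergence of fixed-radius neighbourhoods, with their spins, to independent broadcast trees. We also use two published theorems.

**(F1)** [11; 15, Theorem 2.1]. If $d\lambda^2>1$, there are $\alpha_0>0$ and a randomized estimator $\hat\sigma(G)\in\{\pm1\}^n$ with $|\sum\hat\sigma_i|\le1$ such that $P(|\sum\hat\sigma_i\sigma_i|\ge\alpha_0n)\to1$.

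**(F2)** [6; 17, Theorem 1]. If $t\lambda^2>1$, then $Q_t$ has a unique symmetric fixed point $\pi_t\ne\delta_0$. Moreover $Q_t^r\mu\to\pi_t$ weakly for every symmetric $\mu\neq\delta_0$.

Let $q_j=\pi_t(x^j)$, and define polynomials $a_{ij}$ by

$$\frac{(1-y^2)(z+y)^j}{(1+zy)^{j+1}}=\sum_{i\ge0}a_{ij}(y)z^i .$$

On $\ell^2(\{1,3,5,\dots\})$ define a vector and a matrix by

$$(c_t)_j=|\lambda|^{(j-1)/2}q_{j+1},\qquad (T_t)_{ij}=t\,|\lambda|^{1+(i+j)/2}\,\pi_t(a_{ij}).$$

Lemma 1 shows that $T_t$ is symmetric and compact. If $(1-T_t)v=c_t$ has a solution in $\ell^2$, put

$$J(t)=t\,(c_t\cdot v)-\tfrac t2\|c_t\|^2. \tag{1}$$

By symmetry of $T_t$, this value does not depend on the solution. With observed labels, the information about $\lambda$ per vertex is $J^c(t)=t/(2(1-\lambda^2))$.

**Theorem.** *Let $\theta_0=(d,\lambda)$ with $|\lambda|<1$ and $d\lambda^2>1$.*

**(a)** *The equation $(1-T_d)v=c_d$ is solvable, and $0<J(d)<J^c(d)$.*

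**(b)** *Put $I=\mathrm{diag}(1/(2d),J(d))$, $\Delta_n=n^{-1/2}\nabla\log p_{\theta_0}(G)$ and $L_n(h)=p_{\theta_0+h/\sqrt n}(G)/p_{\theta_0}(G)$. Under $\theta_0$ we have $\Delta_n\Rightarrow N(0,I)$ and, for every $\rho$,*

$$\sup_{|h|\le\rho}\big|\log L_n(h)-h\cdot\Delta_n+\tfrac12h^\top Ih\big|\to0\quad\text{in probability}.$$

**(c)** *Let $\hat\theta_n$ maximize $p_\theta(G)$ over a compact set $\Theta\subset(0,\infty)\times(-1,1)$ with $\theta_0$ in its interior. Then*

$$\sqrt n(\hat\theta_n-\theta_0)=I^{-1}\Delta_n+o_P(1)\Rightarrow N(0,I^{-1}),\qquad 2\log\frac{p_{\hat\theta_n}(G)}{p_{\theta_0}(G)}\Rightarrow\chi^2_2 .$$

*For any continuous prior density on $\Theta$ that is positive at $\theta_0$, the total variation distance between the posterior and $N(\hat\theta_n,(nI)^{-1})$ tends to zero in probability.*

The set $\Theta$ may contain parameters below the threshold. By (b) and (c), the MLE is efficient in the Hájek–Le Cam sense [16, Chapter 8]. We do not treat the critical line $d\lambda^2=1$, more general block models, or the computation of the MLE.

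### Method

The key idea of [1, 2] is to transfer asymptotics from the complete likelihood ratio $L_n^c$ to the observed one, keeping track of label symmetry. The exact relation is

$$L_n(h)=E_{\theta_0}[L_n^c(h)\mid G]. \tag{2}$$

In [1, 2] this average collapses onto the true labelling and its symmetric copies. At bounded degree it does not. We show that the transfer still works, because the posterior variance of the complete score satisfies a law of large numbers.

The main new step is a factorization of the *derivative* of the posterior in $\lambda$. Without it, $\kappa$ extra edges would add information of order at least $\kappa^2$, whereas the complete model allows only order $\kappa$ at typical degrees. This is a Fisher information analogue of the pinning lemma [4, 12]. A cavity computation, in the spirit of [4, 5], then gives (1) at typical degrees. A monotonicity argument extends it to every degree.

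## 2. Regularity of the fixed point

Write $a\oplus b=(a+b)/(1+ab)$. Let $Z^{(j)},X^{(j)}$ be computed without $x_j$. Then $Z=Z^{(j)}(1+\lambda x_jX^{(j)})$ and $X=\lambda x_j\oplus X^{(j)}$. Since $k$ is Poisson,

$$E\sum_{j\le k}Z^{(j)}g(x_j,X^{(j)})=t\,Eg(x,y),\qquad x\sim\mu,\ y\sim Q_t\mu\ \text{independent}. \tag{3}$$

**Lemma 1.** *On $\{t\lambda^2>1\}$, the law $\pi_t$ is weakly continuous in $t$, and $T_t$ is symmetric and compact. If $d\lambda^2>1$, then for $t$ near $d$,*

$$\|T_t-T_d\|+\|c_t-c_d\|\le C|t-d|.$$

*Proof.* Thinning the tree discards information, so $\pi_t$ increases with $t$ in convex order. Every limit point of $\pi_s$ as $s\to t$ is therefore a nontrivial fixed point of $Q_t$. It equals $\pi_t$ by (F2).

*Step 1: a strict inequality.* Let $x,y\sim\pi_d$. For $w\in C[-1,1]$ set

$$(\mathcal Tw)(z)=d\lambda^2E\frac{(1-y^2)^2\,w(\lambda z\oplus y)}{(1+\lambda zy)^3},\qquad \Lambda(w)=E\Big[x\int_0^xw\Big].$$

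The functional $\Lambda$ is a nonzero positive measure. If $f''=w$, then $\mathcal Tw$ is the second derivative of $z\mapsto d\,E[(1+\lambda zy)f(\lambda z\oplus y)]$. We claim that

$$\Lambda(\mathcal Tw)<\Lambda(w)\quad\text{whenever } w>0. \tag{4}$$

This is an infinitesimal form of the stringy tree lemma of [6, 17]. By symmetry we may take $w$ and $f$ even. By (3), the claim then reads

$$E\sum_jx_j\partial_{x_j}\big(Zf(X)\big)<E[ZXf'(X)].$$

For $|b|<1$ let $(P_bf)(a)=\frac12\sum_\pm(1\pm ab)f(a\oplus\pm b)$. This positive operator preserves even convex functions. Put $(Df)(a)=af'(a)$ and $f^*=Df-f$. Differentiation gives

$$(DP_bf+b\,\partial_bP_bf)(a)=(P_bDf)(a)-ab\,[f^*(a\oplus b)-f^*(a\oplus-b)].$$

For even convex $f$, the function $f^*$ is even and nondecreasing on $[0,1]$. Hence $b\,\partial_bP_bf\le P_bDf-DP_bf$. The inequality is strict at $a$ if $f''>0$, $|a|<1$ and $ab\ne0$.

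With $a_j=\lambda x_j$, the average of $Zf(X)$ over the signs of the $x_j$ is $(P_{a_1}\cdots P_{a_k}f)(0)$. Telescoping, and using $(Dg)(0)=0$, gives

$$\sum_ja_j\partial_{a_j}(P_{a_1}\cdots P_{a_k}f)(0)\le(P_{a_1}\cdots P_{a_k}Df)(0).$$

This is strict when $k=2$ and $x_1x_2\ne0$, which has positive probability. So (4) holds.

*Step 2: a contraction.* Let $K_u(z)=(1+\lambda uz)^{-3}$. The expression

$$(\mathcal TK_u)(z)=d\lambda^2E\frac{(1-y^2)^2}{(1+\lambda^2uz+\lambda y(u+z))^3}$$

is symmetric in $u,z$. Thus the positive continuous function $w(z)=\Lambda(K_z)$ satisfies $(\mathcal Tw)(z)=\Lambda(\mathcal TK_z)<w(z)$. By compactness, $\mathcal Tw\le(1-2\gamma)w$ for some $\gamma>0$.

*Step 3: a Lipschitz bound.* Take $f''=w$ and $\nu=\mathrm{sign}(t-d)(\pi_t-\pi_d)$. Then $\nu$ is nonnegative on convex functions. Put $\mu_s=(1-s)\pi_d+s\pi_t$, and write

$$\pi_t-\pi_d=(Q_t\pi_t-Q_d\pi_t)+\int_0^1\partial_sQ_d\mu_s\,ds .$$

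Since $E[Z\mid k]=1$, this gives

$$\nu(f)\le2|t-d|\,\|f\|_\infty+\int_0^1\nu(f_s)\,ds,\qquad f_s(z)=d\,E_{y\sim Q_d\mu_s}[(1+\lambda zy)f(\lambda z\oplus y)].$$

As $t\to d$, we have $f_s''\to\mathcal Tw$ uniformly in $z$ and $s$. So $f_s''\le(1-\gamma)f''$ for $t$ near $d$, and hence $\gamma\,\nu(f)\le2|t-d|\|f\|_\infty$. Since $\min w>0$, it follows that $|\nu(g)|\le C|t-d|\,\|g''\|_\infty$ for all $g\in C^2[-1,1]$.

*Step 4: the matrix.* We have

$$\sum_{i,j\ge0}a_{ij}(y)z^iu^j=\frac{1-y^2}{1-zu+y(z-u)}.$$

So $\pi_t(a_{ij})$ is symmetric in $i,j$ and vanishes when $i+j$ is odd. Parseval's identity on $|z|=1$, where $|z\oplus y|=1$, gives $|a_{ij}|\le1$ on $[-1,1]$. The degree of $a_{ij}$ is at most $i+j+2$, so Markov's inequality for polynomials gives $|a_{ij}''|\le(i+j+2)^4$. The geometric weights make $T_t$ Hilbert–Schmidt, and Step 3 gives the stated bound. ∎

## 3. The posterior in a Poisson model

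In Sections 3–5 the $n$-th model has parameter $\lambda_n\to\lambda$. We drop this subscript in finite-$n$ formulas.

Given $\sigma$, let edges arrive on each pair $e$ as a Poisson process of rate $(1+\lambda\tau_e)/n$. Let $G_t$ be the multigraph at time $t$, and let $M=n^{-1}\sum\sigma_i$. The posterior given the history up to time $t$ depends only on $G_t$. It is proportional to

$$e^{-t\lambda nM^2/2}\prod_{e\in G_t}(1+\lambda\tau_e). \tag{5}$$

Write $\langle\cdot\rangle_t$, or $\langle\cdot\rangle$, for posterior expectation. Put $\sigma_A=\prod_{i\in A}\sigma_i$ and $m_A=\langle\sigma_A\rangle$. The letter $A$ always denotes a finite set of even size.

The next lemma follows the approach of [14, 17].

**Lemma 2.** *Let $t_n\to t$ with $t\lambda^2>1$, and work at time $t_n$.*

*(i) The array $(m_A)$ converges in law to $(x_A)$, where $x_A=\prod_{i\in A}x_i$ and the $x_i$ are i.i.d. with law $\pi_t$.*

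*(ii) If $Y_n(\sigma,G_{t_n})$ is invariant under relabelling vertices and bounded in $L^2$, then $\mathrm{Cov}(Y_n,\sigma_A\mid G_{t_n})\to0$ in $L^1$.*

*Proof.* We first show that $\liminf Em_{12}^2\ge q_2^2$. Fix $\varepsilon>0$ with $(t-\varepsilon)\lambda^2>1$. Let $G'=G_{t_n-\varepsilon}$, and let $G''$ consist of the remaining edges.

By thinning, adding independent uniform edges and merging parallel edges, we can turn $G'$ into an exact sample of the model of Section 1 with fixed parameter $(t-\varepsilon,\lambda')$. Here $\lambda'$ is slightly closer to zero than $\lambda$. So (F1) gives a bisection $\hat\sigma$ whose overlap $\alpha=n^{-1}\sum\hat\sigma_i\sigma_i$ satisfies $|\alpha|\ge\alpha_0$ with probability tending to one. We can estimate $|\alpha|$ consistently, because

$$n^{-1}\sum_{ij\in G''}\hat\sigma_i\hat\sigma_j=\varepsilon\lambda\alpha^2/2+o_P(1).$$

Let $\hat\alpha\in[0,1]$ be the estimate. Set $y_v=\hat\sigma_u$ if $vu$ is the only edge of $G''$ at $v$, and $y_v=0$ otherwise. Given $(\sigma,G',\hat\sigma)$, boundedly many $y_v$ are asymptotically independent, with

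$$P(y_v=\pm1\mid\sigma,G',\hat\sigma)=\varepsilon e^{-\varepsilon}(1\pm\lambda\alpha\sigma_v)/2+o_P(1).$$

The posterior mean for this channel is $\lambda\alpha y_v$. Call its law $\mu_\alpha$.

Choose two uniformly random vertices $i,j$. The empirical law of the spin-labelled $r$-balls of $G'$ has a deterministic limit, so the balls at $i,j$ are asymptotically independent of $\alpha$. Run belief propagation on both balls with inputs $\lambda\hat\alpha y_v$ at depth $r$. Let $Y$ be the product of the two outputs. The unknown sign of $\alpha$ cancels in $Y$.

Both $E\tau_{ij}Y$ and $EY^2$ therefore equal $E\,b_r(\alpha)^2+o(1)$, where $b_r(\alpha)=(Q_{t-\varepsilon}^r\mu_\alpha)(x^2)$ increases with $|\alpha|$. Hence

$$Em_{12}^2\ge2E\tau_{ij}Y-EY^2\ge b_r(\alpha_0)^2-o(1).$$

Let $r\to\infty$ using (F2), and then $\varepsilon\to0$ using Lemma 1. This proves the lower bound.

Now let $X_i^r$ be the belief propagation output at $i$ in $G_{t_n}$, with the true spins at depth $r$ as inputs. The $X_i^r$ are asymptotically i.i.d., and their limit law tends to $\pi_t$ as $r\to\infty$. Condition on the graph and on the spins at distance at least $r$ from $A$. The first factor in (5) varies by a factor $1+o_P(1)$ over the remaining spins. Thus $m_A=E[X_A^r\mid G_{t_n}]+o_{L^2}(1)$. In particular,

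$$E(X_1^rX_2^r-m_{12})^2=E(X_1^rX_2^r)^2-Em_{12}^2+o(1),$$

which vanishes as $n\to\infty$ and then $r\to\infty$. Splitting $A$ into pairs shows that $X_A^r$ is close in $L^2$ to a function of the graph, and hence to $m_A$. This proves (i).

For (ii), take disjoint copies $A_1,\dots,A_N$ of $A$. Exchangeability and Cauchy–Schwarz give

$$E|\mathrm{Cov}(Y_n,\sigma_A\mid G_{t_n})|\le\|Y_n\|_2\Big(N^{-2}\sum_{l,l'}E|\mathrm{Cov}(\sigma_{A_l},\sigma_{A_{l'}}\mid G_{t_n})|\Big)^{1/2}.$$

The off-diagonal terms vanish in the limit by (i). Let $N\to\infty$. ∎

## 4. The posterior variance at good times

Define

$$\phi_e=\frac{\tau_e}{1+\lambda\tau_e},\qquad H_t=\sum_{e\in G_t}\phi_e,\qquad S_t=H_t-\tfrac t2(nM^2-1),\qquad F_t=\langle S_t\rangle_t.$$

Thus $S_t$ and $F_t$ are the complete and observed scores for $\lambda$. Given $\sigma$, the process $S_t$ is a compensated compound Poisson process with bounded jumps. It satisfies $E(S_u-S_t)^2=(u-t)(n-1)/(2(1-\lambda^2))$ for $u\ge t$. The variables $\sqrt nM$ and $H_t/\sqrt n$ are bounded in every $L^p$.

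The process $F_t$ is a martingale for the graph history, so $\Phi_n(t)=EF_t^2/n$ is nondecreasing. It is bounded on compact sets, uniformly in $n$. Put $V_n(t)=\mathrm{Var}(H_t\mid G_t)/n$, which is also bounded in every $L^p$. Then

$$V_n(t)=\mathrm{Var}(S_t\mid G_t)/n+o_{L^1}(1),\qquad EV_n(t)=J^c(t)-\Phi_n(t)+o(1). \tag{6}$$

For $B\ge1$, call a sequence $t_n$ *$B$-good* if

$$\limsup_nE(F_{t_n+2\kappa/n}-F_{t_n})^2\le B\kappa^{3/2}\qquad\text{for }\kappa=1,4,16,\dots$$

Here $n$ may range over a subsequence.

**Proposition 3.** *Let $t_n\to t$ be $B$-good, with $t\lambda^2>1$. Then $(1-T_t)v=c_t$ has a solution with $\|v\|^2\le CB$, and $V_n(t_n)\to J^c(t)-J(t)$ in $L^1$. The constant $C$ is independent of $B$ and locally bounded in $t$.*

*Proof.* The claimed limit does not depend on the solution, so we may pass to subsequences. Work at time $t_n$. Put $\bar H=H-\langle H\rangle$ and $\dot m_A=\langle\bar H\sigma_A\rangle$. This is the derivative of $m_A$ with respect to the $\lambda$ in the edge factors of (5).

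**Step 1: adding edges.** Let $t'=t_n+2\kappa/n$, and keep $H=H_{t_n}$. We have

$$\langle H\rangle_{t'}-\langle H\rangle=(F_{t'}-F_{t_n})-\langle S_{t'}-S_{t_n}\rangle_{t'}+\tfrac{t_n}2\big(\langle nM^2\rangle_{t'}-\langle nM^2\rangle\big).$$

For large $n$, the second moment of this quantity is at most $CB\kappa^{3/2}$.

Let $e_l=\{2l-1,2l\}$, $W_k=\prod_{l\le k}(1+\lambda\tau_{e_l})$ and $w=e^{-\kappa\lambda M^2}$. Given $\sigma$, the new edges are exactly $e_1,\dots,e_k$ with probability

$$(2\kappa/n^2)^k\,e^{-\kappa+\kappa(1+\lambda)/n}\,W_kw.$$

On that event, $\langle H\rangle_{t'}-\langle H\rangle=\langle\bar HW_kw\rangle/\langle W_kw\rangle$. There are $(n)_{2k}/(2^kk!)$ matchings of size $k$, where $(n)_{2k}$ is the falling factorial. Summing over them gives

$$\sum_{k\le n/2}\frac{(n)_{2k}}{n^{2k}}\,\frac{e^{-\kappa}\kappa^k}{k!}\,E\frac{\langle\bar HW_kw\rangle^2}{\langle W_kw\rangle}\le CB\kappa^{3/2}. \tag{7}$$

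For fixed $\kappa$ we have $\|\bar H(w-1)\|_2=O(n^{-1/2})$. Take $\kappa=1$, and use $(n)_{2k}\ge(n/e)^{2k}$ and $W_k\le2^k$. This gives $\|\langle\bar HW_k\rangle\|_2\le K^k\sqrt{k!}$. Expanding $\lambda^k\sigma_{\{1,\dots,2k\}}=\prod_l((1+\lambda\tau_{e_l})-1)$ and enlarging $K$ yields

$$\|\dot m_A\|_2\le K^k\sqrt{k!}\qquad(|A|=2k\le n). \tag{8}$$

The constant $K$ depends on $B$, but not on $k$ or $n$.

**Step 2: a limiting array.** Pass to a subsequence on which $(V_n,(m_A),(\dot m_A))$ converges in law to $(V,m,\dot m)$. By Lemma 2 we can adjoin i.i.d. $x_i\sim\pi_t$ with $m_A=x_A$, conditionally independent of $(V,\dot m)$ given $m$.

The joint law is invariant under finite permutations of the indices and under $x\mapsto-x$. Since infinitely many $x_i$ are nonzero, $m$ determines $x$ up to a global sign.

Fix a Lipschitz function $\psi:\mathbb R\to[-1,1]$. Put $\bar\psi=E\psi(V)$ and $g_A=E[\psi(V)\dot m_A\mid x]$. By the Hewitt–Savage law, applied to the coordinates outside $A$,

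$$g_A=g_{|A|}(x_i:i\in A).$$

Each $g_{2k}$ is square integrable, symmetric in its arguments, and unchanged when they all change sign. Also $g_0=0$.

We claim that integrating any two arguments of $g_{2k+2}$ against $\pi_t$ gives zero. Let $A\subset\{1,\dots,N\}$ with $|A|=2k$. Let $f$ be a bounded continuous function of the correlations $m_{A'}$ with $A'\subset\{1,\dots,N\}$. The average of $\sigma_i\sigma_j$ over $N<i<j\le n$ is $O(M^2+1/n)$. By exchangeability,

$$E[\psi(V_n)f\,\dot m_{A\cup\{N+1,N+2\}}]=O(n^{-1/2}).$$

The integrated function is therefore orthogonal to all such $f$, for every $N$. It is unchanged by a global sign flip, so it is measurable with respect to $m$. Hence it vanishes.

**Step 3: the derivative factorizes.** Put $z_l=x_{2l-1}x_{2l}$ and

$$U_k=\frac{\sum_{S\subset\{1,\dots,k\}}\lambda^{|S|}\,g_{\cup_{l\in S}e_l}}{\prod_{l\le k}(1+\lambda z_l)}.$$

Under $\tilde E$, let the pairs $\omega_l=(x_{2l-1},x_{2l})$ be i.i.d. with density $1+\lambda z_l$ relative to $\pi_t\otimes\pi_t$. Applying Fatou's lemma and Jensen's inequality to (7) gives

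$$\sum_k\frac{e^{-\kappa}\kappa^k}{k!}\,\tilde EU_k^2\le CB\kappa^{3/2}.$$

The function $U_k$ is symmetric in the pairs, and $U_0=0$. By Step 2, integrating out one pair under $\tilde E$ gives $U_{k-1}$. So the kernels $u_j$ in its Hoeffding decomposition do not depend on $k$, and $\tilde EU_k^2=\sum_{j\ge1}\binom kj\|u_j\|^2$. Therefore

$$\sum_{j\ge1}\frac{\kappa^j}{j!}\|u_j\|^2\le CB\kappa^{3/2}.$$

Letting $\kappa\to\infty$ forces $u_j=0$ for all $j\ge2$. Taking $\kappa=1$ gives $\|g_2\|_2^2\le CB$.

Thus $U_k=\sum_lU_1(\omega_l)$. Clearing denominators and inducting on $k$ gives

$$g_{2k}=\sum_{l\le k}g_2(\omega_l)\prod_{l'\ne l}z_{l'}.$$

Since $g_4$ is symmetric,

$$g_2(x_1,x_2)x_3x_4+g_2(x_3,x_4)x_1x_2=g_2(x_1,x_3)x_2x_4+g_2(x_2,x_4)x_1x_3.$$

Multiply by $x_3x_4$ and integrate over $x_3,x_4$. With $\chi(x)=\int g_2(x,y)y\,\pi_t(dy)$, we obtain

$$g_2(x,y)=\xi(x)y+x\xi(y),\qquad \xi(x)=\frac{\chi(x)}{q_2}-\frac{\pi_t(x\chi)}{2q_2^2}\,x .$$

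The function $\xi$ is odd, and $\|\xi\|_2^2\le CB$. For every $A$ we now have $g_A=\sum_{i\in A}\xi(x_i)\,\partial_{x_i}x_A$.

This yields a chain rule. Let $f$ be a continuous function and $R$ a smooth function of $\lambda$ and finitely many $m_A$. Put $\dot R=\partial_\lambda R+\sum_A\dot m_A\,\partial R/\partial m_A$. Since (8) gives uniform integrability,

$$E[\psi(V_n)f\dot R]\to E[f\,\mathcal DR],\qquad \mathcal D=\bar\psi\,\partial_\lambda+\sum_i\xi(x_i)\partial_{x_i}. \tag{9}$$

On the right we substitute $m_A=x_A$.

**Step 4: adding a vertex.** Add a vertex $0$ with an independent uniform spin. Join it to each $i$ by a Poisson number of edges with mean $\frac{t_n}n(1+\lambda\tau_{0i})$. Mark quantities in the enlarged graph by $+$. This graph is exchangeable in all $n+1$ vertices. For odd $j$, the variables

$$Y_e=\psi(V_n^+)\,(m_e^+)^j\,\dot m_e^+$$

therefore satisfy $EY_{01}=EY_{12}$. We compute both limits.

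The event that $0$ has a multiple edge, or is adjacent to $1$ or $2$, has probability $O(1/n)$. It contributes $o(1)$, because $\|Y_e\|_4=O(\sqrt n)$.

Given the spins, the edges at $0$ go exactly to $3,\dots,k+2$ with probability $(t_n/n)^ke^{-t_n}Ww$, where now

$$W=\prod_{i=3}^{k+2}(1+\lambda\tau_{0i}),\qquad w=e^{-t_n\lambda\sigma_0M}.$$

Let $\langle\cdot\rangle$ also average over a uniform $\sigma_0$. On this event the posterior is reweighted by $Ww$, and $H^+=H+\partial_\lambda W/W$. For $e\in\{01,12\}$ we get

$$EY_e=\sum_k\binom{n-2}k\Big(\frac{t_n}n\Big)^ke^{-t_n}\,E\Big[\psi(V_n^+)(m_e^+)^j\big\langle(\tau_e-m_e^+)(\bar HW+\partial_\lambda W)w\big\rangle\Big]+o(1). \tag{10}$$

Expand $W$ into monomials, and write $w=1-t_n\lambda\sigma_0M+O(M^2)$. The terms containing $\bar H$ are of three kinds:

- correlations $\dot m_A$ with $A\subset\{1,\dots,k+2\}$;
- averages $\langle\bar H\sigma_OM\rangle=n^{-1}\sum_i\dot m_{O\triangle\{i\}}$, with $O\subset\{1,\dots,k+2\}$ of odd size;
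- remainders of size $O(n^{-1/2})$ in $L^2$.

By (8), the $k$-th summand of (10) is at most $K_1^{k+1}\sqrt{(k+3)!}/k!$ for a constant $K_1$, uniformly in $n$. We may therefore take limits term by term.

Fix $k$ and put $R=\langle\tau_eW\rangle/\langle W\rangle$. Then $m_e^+-R\to0$ in probability. Also $V_n^+-V_n\to0$ in probability, by Lemma 2(ii) applied to $\bar H/\sqrt n$ and $\bar H^2/n$. The $L^2$ bounds allow both substitutions in (10).

Terms of the second kind vanish in the limit. Indeed, by exchangeability and (9), their limits have the form $E[f\,\mathcal D(x_Ox_{k+3})]$, where $f$ depends only on $x_1,\dots,x_{k+2}$. This is zero because $\pi_t(x)=\pi_t(\xi)=0$.

We may thus replace $w$ by $1$. Since $\langle(\tau_e-R)(\bar HW+\partial_\lambda W)\rangle=\langle W\rangle\dot R$, the chain rule (9) gives

$$EY_e\to E[Z\,R^j\,\mathcal DR].$$

Here $k\sim\mathrm{Poisson}(t)$, and $Z,X$ are built from $x_3,\dots,x_{k+2}$. We have $R=x_1x_2$ for $e=12$ and $R=Xx_1$ for $e=01$. Using $E[ZX^{j+1}]=q_{j+1}$, the two limits are

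$$2q_{j+1}\,\pi_t(x^j\xi)\qquad\text{and}\qquad q_{j+1}\big(E[ZX^j\mathcal DX]+\pi_t(x^j\xi)\big).$$

They are equal, and $q_{j+1}>0$. Put $\eta(x)=\bar\psi x+\lambda\xi(x)$, so that $\mathcal D(\lambda x_i)=\eta(x_i)$. By (3), with $x,y\sim\pi_t$ independent,

$$\pi_t(x^j\xi)=E[ZX^j\mathcal DX]=t\,E\Big[\eta(x)\frac{(1-y^2)(\lambda x+y)^j}{(1+\lambda xy)^{j+1}}\Big]=t\sum_{i\text{ odd}}\lambda^i\pi_t(a_{ij})\,\pi_t(x^i\eta).$$

Set $v_j^\psi=|\lambda|^{(j-1)/2}\pi_t(x^j\eta)$. Multiplying by $\lambda|\lambda|^{(j-1)/2}$ gives

$$(1-T_t)v^\psi=\bar\psi\,c_t,\qquad\|v^\psi\|^2\le CB. \tag{11}$$

The choice $\psi\equiv1$ gives the required solution $v$. For general $\psi$, symmetry of $T_t$ gives $c_t\cdot v^\psi=\bar\psi\,(c_t\cdot v)$.

**Step 5: the variance is deterministic.** We have $n^{-1}\sum_{e\in G_{t_n}}\phi_e^2\to J^c(t)$ in $L^2$. Hence

$$J^c(t)-V_n=\frac1n\sum_{e\in G_{t_n}}\big(\langle\phi_e^2\rangle-\langle\phi_e\bar H\rangle\big)+o_{L^1}(1).$$

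If we add an edge $12$ to the graph, its summand in the enlarged graph equals $(m_{12}^2-\dot m_{12})/(1+\lambda m_{12})^2$, by (5). Adding it changes $V_n$ by $o_P(1)$, as in Step 4. The Mecke formula for Poisson processes and (9) give

$$E[\psi(V)(J^c(t)-V)]=\lim_n\frac t2E\Big[\psi(V_n)\frac{m_{12}^2-\dot m_{12}}{1+\lambda m_{12}}\Big]=\frac t2E\frac{\bar\psi x^2y^2-2\xi(x)y}{1+\lambda xy}.$$

Expanding the denominator,

$$E\frac{x^2y^2}{1+\lambda xy}=\|c_t\|^2,\qquad E\frac{\xi(x)y}{1+\lambda xy}=\bar\psi\|c_t\|^2-c_t\cdot v^\psi .$$

So $E[\psi(V)(J^c(t)-V)]=\bar\psi J(t)$ for every $\psi$. This forces $V=J^c(t)-J(t)$ almost surely. The $L^p$ bounds give convergence in $L^1$. ∎

## 5. From good times to every degree

**Proposition 4.** *Let $d\lambda^2>1$. Then $(1-T_d)v=c_d$ is solvable. Whenever $t_n\to d$ and $\lambda_n\to\lambda$,*

$$V_n(t_n)\to J^c(d)-J(d)>0\quad\text{in }L^1.$$

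*Proof.* Since $F$ is a martingale, $E(F_{t+2\kappa/n}-F_t)^2=n(\Phi_n(t+2\kappa/n)-\Phi_n(t))$. Summing over powers of four up to $\sqrt n$ gives, for $n\ge4$,

$$\int_0^{d+1}\sum_{\kappa=4^j\le\sqrt n}\kappa^{-3/2}E(F_{t+2\kappa/n}-F_t)^2\,dt\le4\Phi_n(d+2)\le C.$$

For small $\delta$ we can therefore choose $(C/\delta)$-good sequences $s_n\in[d-2\delta,d-\delta]$ and $u_n\in[d+\delta,d+2\delta]$. From any subsequence, extract one along which $s_n\to s$ and $u_n\to u$. Proposition 3 gives solutions $v_s,v_u$ of norm $O(\delta^{-1/2})$.

If $a\in\ker(1-T_d)$, then Lemma 1 gives

$$a\cdot c_d=a\cdot(c_d-c_s)+a\cdot(T_d-T_s)v_s=O(\sqrt\delta).$$

As $\delta$ is arbitrary, $c_d$ is orthogonal to this kernel. The Fredholm alternative provides a solution $v_d$, which we fix. Next,

$$c_s\cdot v_s-c_d\cdot v_d=(c_s-c_d)\cdot(v_s+v_d)+v_d\cdot(T_s-T_d)v_s=O(\sqrt\delta).$$

The same holds for $u$. So $J(s)$ and $J(u)$ are within $O(\sqrt\delta)$ of $J(d)$.

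By (6) and Proposition 3, $\Phi_n(s_n)\to J(s)$ and $\Phi_n(u_n)\to J(u)$. Eventually $s_n<t_n<u_n$, so monotonicity gives $\Phi_n(u_n)-\Phi_n(t_n)\le C\sqrt\delta+o(1)$. The residuals $N_t=(S_t-F_t)/\sqrt n$ therefore satisfy

$$\|N_{u_n}-N_{t_n}\|_2\le C\delta^{1/4}+o(1).$$

We know that $\langle N_{u_n}^2\rangle_{u_n}\to J^c(u)-J(u)$ in $L^1$. Condition on the history up to $t_n$ and use (6). This gives

$$\|V_n(t_n)-J^c(d)+J(d)\|_1\le C\delta^{1/4}+o(1).$$

The subsequence and $\delta$ were arbitrary, so the convergence follows.

It remains to show that the limit is positive. Pair up the isolated edges of the graph at random. Reveal the sum of the four spins in each group, and all spins outside the groups. This fixes $M$, so the groups are conditionally independent by (5).

In a group with sum zero, the two edge signs are $(1,1)$ or $(-1,-1)$, with weights $2(1+\lambda)^2$ and $4(1-\lambda)^2$. Each such group contributes an amount bounded away from zero to the conditional variance of $H$. There are of order $n$ isolated edges with opposite spins, so the expected number of such groups is of order $n$. Conditioning reduces expected variance, and hence $\liminf EV_n>0$. ∎

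## 6. Proof of the theorem

We return to the model of Section 1. Write $|G|$ for the number of edges.

### Transfer from the Poisson model

Let $\theta_n\to\theta_0$, with edge probabilities $p_\pm$. Choose the Poisson model with edge means $o_\pm=p_\pm/(1-p_\pm)$. Its parameters also tend to $\theta_0$. On simple graphs, the ratio of the two complete likelihoods is

$$\prod_{i<j}\frac{e^{o_{\tau_{ij}}}}{1+o_{\tau_{ij}}}=\exp(\beta_n+\beta_n'M^2),$$

with $\beta_n,\beta_n'$ bounded. So the Bernoulli law has bounded density with respect to the Poisson law, and the two posteriors differ by a weight $1+O(M^2)$. In both models $H=(\sum_{e\in G}\tau_e-\lambda|G|)/(1-\lambda^2)$. Proposition 4 and the moment bounds therefore give, under $\theta_n$,

$$n^{-1}\mathrm{Var}_{\theta_n}(H\mid G)\to J^c(d)-J(d)\quad\text{in }L^2. \tag{12}$$

### Local asymptotic normality

For a general parameter $\theta=(d',\lambda')$, up to a term not depending on $\theta$,

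$$\log p_\theta^c=|G|\log d'-\frac{d'n}2+\sum_{e\in G}\log(1+\lambda'\tau_e)+r_n(\theta).$$

The remainder and its first two derivatives are $O(1+nM^2+|G|/n)$, so they are bounded in every $L^p$. Thus $n^{-1/2}\nabla\log p_\theta^c$ and $n^{-1}\nabla^2\log p_\theta^c$ are bounded in every $L^p(P_\theta)$, uniformly on compact sets.

If $|\theta'-\theta|=O(n^{-1/2})$, each pair of vertices contributes a factor $1+O(n^{-2})$ to any fixed moment of $p^c_{\theta'}/p^c_\theta$ given $\sigma$. These moments are therefore bounded. By (2), so are those of $p_{\theta'}/p_\theta$.

Differentiating (2) twice gives Louis's identity [9]:

$$-\nabla^2\log p_\theta=E_\theta[-\nabla^2\log p^c_\theta\mid G]-\mathrm{Cov}_\theta(\nabla\log p_\theta^c\mid G).$$

By (12), $-n^{-1}\nabla^2\log p_{\theta_n}\to I$ in $L^2(P_{\theta_n})$. If $\theta_n-\theta_0=O(n^{-1/2})$, Cauchy–Schwarz gives the same limit in $L^1(P_{\theta_0})$. This holds for every such sequence. Taylor's formula with integral remainder then gives, for each $h$,

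$$\log L_n(h)=h\cdot\Delta_n-\tfrac12h^\top Ih+o_P(1).$$

The variables $\Delta_n$ are tight, and $L_n(h)$ is uniformly integrable with mean one. Every limit point $\Delta$ therefore satisfies $Ee^{h\cdot\Delta}=e^{h^\top Ih/2}$ for all $h$. Hence $J(d)\ge0$ and $\Delta_n\Rightarrow N(0,I)$.

Finally, (2) gives $E|\nabla L_n(h)|^4\le E|\nabla L_n^c(h)|^4\le C$ on compact sets. By Kolmogorov's criterion, $L_n$ is tight in the uniform norm there. The expansion is therefore locally uniform, which proves (b).

### Tests against distant parameters

Let $\Theta'\subset(0,\infty)\times(-1,1)$ be a compact rectangle containing $\Theta$ in its interior.

**Lemma 5.** *For every $\zeta>0$ there are events $\mathcal A_n$, depending on $G$ and auxiliary randomness, such that $\liminf P_{\theta_0}(\mathcal A_n)\ge1-\zeta$ and*

$$P_{\theta_0+h/\sqrt n}(\mathcal A_n)\le C|h|^{-6}\qquad\text{whenever }\theta_0+h/\sqrt n\in\Theta'.$$

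*Proof.* Fix $\varepsilon>0$ with $(1-\varepsilon)d\lambda^2>1$. Put each edge in $G''$ with probability $\varepsilon$, and in $G'$ otherwise. Apply to $G'$ the estimator of (F1) for the parameter $((1-\varepsilon)d,\lambda)$. Let $\hat\sigma$ be its output and $\alpha$ its overlap with $\sigma$. With $(b_{ij})$ the adjacency matrix of $G''$, put

$$Y_1=\frac1n\sum_{i\ne j}\hat\sigma_ib_{ij}\hat\sigma_j,\qquad Y_2=\frac1n\sum_{i,j,k\text{ distinct}}\hat\sigma_ib_{ij}b_{jk}\hat\sigma_k.$$

Let the true parameter be any $\theta=(d',\lambda')\in\Theta'$. We do not assume that $\hat\sigma$ is accurate under $\theta$. Given $(\sigma,G',\hat\sigma)$, the $b_{ij}$, $i<j$, are independent. Their means are zero on $G'$ and $\frac{\varepsilon d'}n(1+\lambda'\tau_{ij})+O(n^{-2})$ elsewhere. Since $\hat\sigma$ is balanced,

$$E_\theta[Y_r\mid\sigma,G',\hat\sigma]=(\varepsilon d'\lambda')^r\alpha^2+O(n^{-1}+|G|n^{-2}),\qquad r=1,2.$$

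The conditional sixth central moment of $Y_r$ is $O(n^{-3})$. To see this, expand it over six-tuples of paths. A term vanishes unless each path shares an edge with another, so the union has at most three components. Each of the finitely many shapes contributes $O(n^{-6+\#\text{vertices}-\#\text{edges}})=O(n^{-3})$.

Consequently

$$U(\theta)=\sqrt n\,\big(\,\big|2|G|/n-d'\big|+|Y_2-\varepsilon d'\lambda'Y_1|\,\big)$$

is bounded in $L^6(P_\theta)$, uniformly on $\Theta'$. Take

$$\mathcal A_n=\{U(\theta_0)\le K,\ |Y_1|\ge\varepsilon d|\lambda|\alpha_0^2/2\}.$$

By (F1), this has the required probability under $\theta_0$ when $K$ is large. The map $(d',\lambda')\mapsto(d',d'\lambda')$ is bi-Lipschitz on $\Theta'$. So on $\mathcal A_n$ we have $\sqrt n|\theta-\theta_0|\le C(U(\theta)+K)$. Markov's inequality finishes the proof. ∎

### Conclusion

Suppose $J(d)=0$. Then (b) gives $L_n(0,h_2)\to1$ in probability for every $h_2$. The corresponding laws of $G$ would merge in total variation, contradicting Lemma 5 for large $h_2$. Thus $J(d)>0$. Together with Proposition 4, this proves (a).

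For (c) we bound the tails of $L_n$, in the manner of [8]. On a unit square $\square$, every smooth $f$ satisfies

$$\sup_\square|f|\le\int_\square\big(|f|+|\partial_1f|+|\partial_2f|+|\partial_1\partial_2f|\big).$$

Apply this to $f(h)=p_{\theta_0+h/\sqrt n}(G)$. The ratios $\partial_if/f$ and $\partial_1\partial_2f/f$ are conditional expectations of their complete-data counterparts. They are therefore bounded in $L^2(P_{\theta_0+h/\sqrt n})$, uniformly on $\Theta'$. Cauchy–Schwarz and Lemma 5 give

$$E_{\theta_0}\Big[1_{\mathcal A_n}\sup_\square L_n\Big]\le C\sup_{h\in\square}P_{\theta_0+h/\sqrt n}(\mathcal A_n)^{1/2}\le C\,\mathrm{dist}(0,\square)^{-3}.$$

Sum over the lattice squares meeting $\Gamma_\rho=\{h:|h|\ge\rho,\ \theta_0+h/\sqrt n\in\Theta\}$. For large $\rho$ and $n$,

$$E_{\theta_0}\Big[1_{\mathcal A_n}\Big(\sup_{\Gamma_\rho}L_n+\int_{\Gamma_\rho}L_n\Big)\Big]\le C/\rho. \tag{13}$$

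Since $L_n(0)=1$ and $\zeta$ is arbitrary, (13) shows that $\sqrt n(\hat\theta_n-\theta_0)$ is tight. The uniform expansion in (b), with $I$ positive definite, now gives

$$\sqrt n(\hat\theta_n-\theta_0)=I^{-1}\Delta_n+o_P(1),\qquad 2\log\frac{p_{\hat\theta_n}(G)}{p_{\theta_0}(G)}=\Delta_n^\top I^{-1}\Delta_n+o_P(1).$$

Finally, let $\varpi$ be the prior density, extended by zero outside $\Theta$. By (b) and (13),

$$\int\big|\varpi(\theta_0+h/\sqrt n)L_n(h)-\varpi(\theta_0)e^{h\cdot\Delta_n-h^\top Ih/2}\big|\,dh\to0$$

in probability. Normalizing gives the statement about the posterior. This proves (c). ∎
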